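\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\PL}{\operatorname{PL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\cj}[2]{{}^{#1}{#2}}

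\begin{document}

\title[Kazhdan groups of PL homeomorphisms]{Kazhdan groups of piecewise linear homeomorphisms in dimension two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a closed connected surface $M$, we show that every finite set of piecewise linear (PL) homeomorphisms of $M$ isotopic to the identity lies in an infinite simple group of PL homeomorphisms with Kazhdan's property (T). Thus the finiteness of Kazhdan groups of PL circle homeomorphisms, due to Lodha--Matte Bon--Triestino and Cornulier, fails on every closed surface. We also obtain a minimal PL action of an infinite simple Kazhdan group on each closed connected smoothable manifold of dimension $d\ge 3$. The proof rests on a criterion for property (T) which only requires almost fixed points for a subgroup supported in a ball.
\end{abstract}

\maketitle

\section{Introduction}

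\subsection{Property (T) as an Obstruction to Actions}
For a countable group $\Gamma$ acting on a compact manifold $M$, one can often build an isometric action of $\Gamma$ on a Hilbert space whose translation part measures the failure to preserve some geometric structure on $M$. If $\Gamma$ has \emph{Kazhdan's property (T)}, every such action has a fixed point \cite{BHV}. This yields an invariant structure and, in favourable cases, forces the action on $M$ to factor through a finite group. Fixed point properties of this kind are central to the Zimmer program, see e.g.\ \cite{BFH}, and \cite{TZ} for recent work on smooth measure-preserving actions of Kazhdan groups.

A basic problem is therefore to decide which transformation groups contain an infinite Kazhdan group. We consider it for the group $\PL(M)$ of piecewise linear homeomorphisms of $M$. Each of these has only finitely many pieces, since $M$ is compact.

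\subsection{One-Dimensional Case}
Navas \cite{Nav} proved that Kazhdan groups of $C^r$ circle diffeomorphisms are finite if $r>3/2$. Dahmani, Fujiwara and Guirardel \cite{DFG} proved the same for interval exchanges. The PL case, proposed by Navas (see \cite[\S1]{NavICM}), was settled independently by Lodha, Matte Bon and Triestino \cite{LMT} and by Cornulier \cite{Cor}: \emph{every Kazhdan subgroup of $\PL(S^1)$ is finite.} Their arguments use that a PL map of the circle has finitely many singular points. For instance, the jumps of the logarithm of the derivative form a cocycle with values in $\ell^2(S^1)$.

\subsection{Higher-Dimensional Case}
The method of \cite{LMT} works in any dimension for maps with countably many singularities. This excludes PL maps in dimension $d\ge2$, which are singular along hypersurfaces. Calegari and Rolfsen \cite{CR} found another obstruction: the orientation-preserving PL homeomorphisms of a connected manifold which fix a hypersurface pointwise form a locally indicable\footnote{Each nontrivial finitely generated subgroup surjects onto $\Z$.} group. In particular, no nontrivial Kazhdan group of PL homeomorphisms is supported in a ball.

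In the other direction, $\mathrm{SL}_d(\Z)$ is Kazhdan for $d\ge3$ and acts linearly on the $d$-torus. The action of $\mathrm{SL}_3(\Z)$ on $S^2$ is projective, and not PL. The work closest to ours is the recent theorem of Fournier-Facio, Sauer and Schesler \cite{FSS} that the higher Brin--Thompson groups are Kazhdan. These groups act on cubes by piecewise affine bijections, which are however discontinuous. To our knowledge, there was no closed surface $M$ for which it had been decided whether $\PL(M)$ contains an infinite Kazhdan group.

\subsection{Outline of the Results}
Theorem~\ref{thm:main} settles this problem for all closed surfaces. Not only are there infinite Kazhdan subgroups, but the identity component $\PL_0(M)$ is a directed union of infinite simple ones. The existence statement extends to all closed connected smoothable manifolds of dimension $d\ge2$. We deduce that a compact connected surface carries an infinite Kazhdan group of PL homeomorphisms exactly when its boundary is empty (Corollary~\ref{cor:surf}), and that the breakpoint cocycle has no counterpart on closed surfaces (Corollary~\ref{cor:fix}).

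By \cite{CR}, property (T) cannot come from Kazhdan subgroups supported in charts. We use instead a finitely generated group $H$, supported in a ball, such that a rescaled copy of $H$ inside $H$ almost has fixed points in every action of $H$ on a Hilbert space. This comes from a counting argument. We place $N^n$ disjoint copies of $H$ on a self-similar set which is covered, in each relevant direction, by only $(N-1)^n$ thin slabs. The energies of the copies add up, while their sum is controlled by the number of slabs. Theorem~\ref{thm:crit} is an abstract criterion which turns this local information into property (T).

\subsection{Outline of the Paper}
Section~\ref{sec:setting} contains the definitions, the two theorems, and the proofs of the corollaries. In Section~\ref{sec:PL} we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:crit}. The key step is the local vanishing result, Proposition~\ref{prop:local} in \S\ref{sec:local}. The proof of Theorem~\ref{thm:crit}, in Section~\ref{sec:crit}, does not use Section~\ref{sec:PL}.

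\section{Setting, Definitions, and Statement of Results}\label{sec:setting}

\subsection{PL Homeomorphisms. Actions on Hilbert Spaces}
For a compact PL manifold $M$, let $\PL_0(M)$ be the group of PL homeomorphisms which are PL isotopic to the identity. We call $M$ \emph{smoothable} if its PL structure comes from a smooth triangulation of a smooth manifold. This is always the case in dimensions two and three. A \emph{PL map on $\R^d$} is a continuous map which is affine on each cell of a \emph{finite} polyhedral subdivision. The support of a homeomorphism is the closure of the set of points which it moves.

All groups are discrete. We write $\cj gh=ghg^{-1}$ and $[a,b]=aba^{-1}b^{-1}$. We often use that $\cj gh$ only depends on $h$ and on the restriction of $g$ to $\supp h$.

A \emph{Hilbert action} is an action by affine isometries on a real Hilbert space $\cH$. For a finite family $T$ of group elements and $x\in\cH$, we set
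\[
\Delta_T(x)=\Bigl(\sum_{t\in T}\|tx-x\|^2\Bigr)^{1/2},\qquad e(T)=\inf_{x\in\cH}\Delta_T(x)^2 .
\]
The \emph{energy} $e(T)$ does not change when $T$ is conjugated by an element of the acting group.

\begin{definition}[Negligible Subgroup]
A finitely generated subgroup $A$ of a group $H$ is \emph{negligible in $H$} if, for every Hilbert action of $H$, we have $e(T)=0$ for some (hence every) finite generating set $T$ of $A$.
\end{definition}

Equivalently, the restriction map $\overline H^1(H,\pi)\to\overline H^1(A,\pi)$ in reduced cohomology vanishes for every orthogonal representation $\pi$ of $H$.

\subsection{Kazhdan Groups of PL Homeomorphisms (Theorem~\ref{thm:main} and Corollaries~\ref{cor:surf}--\ref{cor:fix})}

\begin{thm}[Kazhdan Groups of PL Homeomorphisms]\label{thm:main}
Let $M$ be a closed connected smoothable PL manifold of dimension $d\ge2$. Then $\PL_0(M)$ contains an infinite, finitely generated, simple group $\Gamma$ which has property (T) and acts minimally on $M$. If $d=2$, then $\Gamma$ can be chosen to contain any given finite subset of $\PL_0(M)$.
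\end{thm}

The proof is completed in \S\ref{sec:proofmain}. We do not assume that $M$ is orientable.

\begin{cor}[Compact Surfaces]\label{cor:surf}
Let $M$ be a compact connected surface. Then $\PL(M)$ contains an infinite Kazhdan group if and only if $\partial M=\emptyset$.
\end{cor}

\begin{proof}
If $\partial M=\emptyset$, apply Theorem~\ref{thm:main}. The converse follows from earlier work. Let $\partial M\neq\emptyset$ and let $\Gamma\subset\PL(M)$ be Kazhdan. Lifting to the orientation cover if needed, we may assume that $M$ is orientable. A finite index subgroup of $\Gamma$ preserves the orientation and a boundary circle. By \cite{LMT,Cor}, a further finite index subgroup fixes this circle pointwise. This subgroup is Kazhdan, and locally indicable by \cite{CR}. Hence it is trivial.
\end{proof}

\begin{cor}[No Breakpoint Cocycle]\label{cor:fix}
Let $M$ be a closed connected surface. In any Hilbert action of $\PL_0(M)$, every finitely generated subgroup has a fixed point.
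\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}, such a subgroup lies in a Kazhdan subgroup of $\PL_0(M)$.
\end{proof}

\begin{remark}[Comparison with Linear Actions]
Being infinite, finitely generated and simple, $\Gamma$ has no nontrivial finite quotient and, by Malcev's theorem, no nontrivial finite-dimensional linear representation. So the actions in Theorem~\ref{thm:main} are not induced by linear groups, even when $M$ is a torus of dimension $d\ge3$.
\end{remark}

\begin{remark}[The Case $d\ge3$]
In all dimensions, $\Gamma$ can be chosen to contain any finite subset of the group $G(M)\subset\PL_0(M)$ defined in \S\ref{sec:tame}. We prove that $G(M)=\PL_0(M)$ only for $d=2$. Smoothability is used only in Lemma~\ref{lem:tame}.
\end{remark}

\subsection{A Criterion for Property (T) (Theorem~\ref{thm:crit})}

\begin{thm}[From Negligible Subgroups to Property (T)]\label{thm:crit}
Let $H\subset\Gamma$ be finitely generated groups, and let $K_1,\dots,K_J$ be subgroups of $\Gamma$. Set $\Gamma_0=\{1\}$ and
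\begin{equation}\label{eq:chain}
\Gamma_j=\bigl\langle\, K_j\cup\{k\in\Gamma_{j-1}\mid \cj k{K_j}\subset K_j\}\,\bigr\rangle,\qquad 1\le j\le J .
\end{equation}
Assume the following.
\begin{enumerate}
\item[(a)] There is $g\in\Gamma$ such that $\cj gH$ is contained in $H$ and negligible in $H$.
\item[(b)] Each $K_j$ is conjugate in $\Gamma$ to a subgroup of $H$, and $H\subset K_J$.
\item[(c)] $\Gamma_J=\Gamma$.
\end{enumerate}
Then $\Gamma$ has property (T).
\end{thm}

\begin{remark}[Comparison with Shalom and Mimura]
The idea of enlarging the stabiliser of a point by a minimal distance argument, in an action without almost fixed points, is due to Shalom \cite{Sh2} and was developed by Mimura \cite{Mi}. Their starting point is relative property (T), which provides true fixed points for the subgroups involved. Hypothesis (a) only provides almost fixed points. We make up for this in \S\ref{sec:halve} and \S\ref{sec:limit}.
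\end{remark}

\section{Proof of Theorem~\ref{thm:main} on Kazhdan Groups of PL Homeomorphisms}\label{sec:PL}

\subsection{Toolbox. Ridge Maps and Slides}\label{sec:tool}
We let $|\cdot|$ be the supremum norm on $\R^d$, and we put $Q=[-1,1]^d$ and $\delta(p)=p/2$. For $a\in\R$ and $b\ge0$, put $[a]_b=\max\{-b,\min\{a,b\}\}$.

\begin{definition}[Ridge Maps]
An \emph{axis} is a pair $\alpha=(\ell,v)$ of a linear form on $\R^d$ and a vector, with $\ell(v)=1$. For an increasing PL homeomorphism $f$ of $\R$, the \emph{ridge map} $f^\alpha$ is given by
\[
f^\alpha(tv+w)=f(t)v+w,\qquad t\in\R,\ w\in\ker\ell .
\]
We denote by $\cG$ the group generated by all ridge maps, by $\cG_c$ its subgroup of compactly supported elements, and we set $\cG_c'=[\cG_c,\cG_c]$.
\end{definition}

The group $\widehat\cG$ generated by $\cG$ and the affine group normalises $\cG$, $\cG_c$ and $\cG_c'$.

For $\lambda>0$, let $\eta^\pm_\lambda:\R\to\R$ be multiplication by $\lambda$ on $\{\pm t\ge0\}$ and the identity on the other half-line. The \emph{basic maps} are the \emph{hinges} $(\eta_\lambda^\pm)^\alpha$ and the translations $(t\pm1)^\alpha$. They generate $\cG$. Indeed, every translation is basic for a suitable axis, and every increasing PL homeomorphism of $\R$ is a product of translations and maps $\eta^\pm_\lambda$. Similarly, $t+1$ and $\eta_2^\pm$ generate the group of \emph{dyadic} maps of $\R$, whose breakpoints lie in $\Z[\frac12]$ and whose pieces have the form $2^kt+c$ with $k\in\Z$, $c\in\Z[\frac12]$.

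\begin{definition}[Slides]
A \emph{slide} is a homeomorphism of $\R^d$ of the form $p\mapsto p+\chi(p)v$, where $v\neq0$ and $\chi$ is a compactly supported PL function.
\end{definition}

A map of this form is a homeomorphism if and only if $1+\partial_v\chi>0$ on all $d$-dimensional pieces. For example, let $u\in\{-1,0,1\}^d$ and $\omega(p)=\max\{0,3-|p|\}$. The product $g_u$ of the $d$ slides $p\mapsto p+\frac12[u_i-p_i]_{\omega(p)}e_i$ satisfies
\begin{equation}\label{eq:gu}
\supp g_u\subset 3Q,\qquad g_u(p)=(p+u)/2\quad\text{for } p\in Q .
\end{equation}

For $d\ge2$, write $p=(t,w)\in\R\times\R^{d-1}$. Let $\cC$ be the vector space of compactly supported PL functions on $\R^{d-1}$, and put $\sh_\beta(t,w)=(t+\beta(w),w)$ for $\beta\in\cC$. Let $\cF$ be the group of PL homeomorphisms $f(t,w)=(f_w(t),w)$ such that, for some $R$ and some $\rho(f)\in\cC$,
\[
f=\id\ \text{ on }\{|w|\ge R\}\cup\{t\le-R\},\qquad f=\sh_{\rho(f)}\ \text{ on }\{t\ge R\}.
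\]
The map $\rho:\cF\to\cC$ is a homomorphism. Its kernel $\cF_c$ consists of the slides with $v=e_1$. We call $\partial_tf_w$ the \emph{slope} of $f$. It determines $f$. For $\beta,\chi\in\cC$ with $\chi\ge0$ and for $\lambda>0$, let $\mu(\beta,\chi,\lambda)\in\cF$ have slope $\lambda$ on the \emph{lens} $\{\beta(w)<t<\beta(w)+\chi(w)\}$ and slope $1$ elsewhere. Explicitly,
\begin{equation}\label{eq:mu}
\mu(\beta,\chi,\lambda)=\cj{\sh_\beta}{(\eta^+_\lambda\times\id)}\circ\cj{\sh_{\beta+\chi}}{(\eta^+_{1/\lambda}\times\id)} .
\end{equation}

\begin{lemma}[Slides Are Products of Ridge Maps]\label{lem:slide}
For $d\ge1$, every slide belongs to $\cG$. For $d\ge2$, the group $\cF$ is generated by the maps $\mu(\beta,\chi,\lambda)$ and is contained in $\cG$.
\end{lemma}

\begin{proof}
We start with the claim on generators. Let $f\in\cF$, and take a finite hyperplane arrangement on whose chambers $f$ is affine. By continuity, the slope does not jump across a wall parallel to $e_1$. It is thus constant on each chamber of the arrangement formed by the remaining hyperplanes. Such a chamber on which the slope is not $1$ is bounded. So it has the form $\{\beta^-(w)<t<\beta^+(w)\}$, with $\beta^-$ a maximum and $\beta^+$ a minimum of affine functions. It is a lens: take $\chi=\max\{0,\beta^+-\beta^-\}$, and $\beta\in\cC$ equal to $\beta^-$ on $\supp\chi$.

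Hence $f$ has constant slope on each of $n$ disjoint lenses, for some $n$, and slope $1$ almost everywhere else. If $n=0$ then $f=\id$. Otherwise, let $\mu$ be the map \eqref{eq:mu} given by the first lens and its slope. Since $\mu$ sends lenses to lenses, $f\mu^{-1}$ has the same description with $n-1$ lenses. The claim follows by induction on $n$.

We prove the other claims by induction on $d$. For $d=1$, a slide is a ridge map. Let $d\ge2$. After a linear change of coordinates any slide lies in $\cF$. So, by \eqref{eq:mu}, it suffices to show that $\sh_\beta\in\cG$ for $\beta\in\cC$. Take $c$ so large that
\[
k(w)=(w_1+\beta(w)/c,\,w_2,\dots,w_{d-1})
\]
is a slide of $\R^{d-1}$. By induction, $\id\times k\in\cG$. The linear map $A(t,w)=(t+cw_1,w)$ lies in $\cG$, since $A=(2t)^{(w_1,\,e_2+2ce_1)}\circ(t/2)^{(w_1,\,e_2)}$. Finally, $(\id\times k)^{-1}A\,(\id\times k)=A\,\sh_\beta$.
\end{proof}

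From now on $d\ge2$. Let $\cR$ be a finite symmetric set of basic maps, each given with an axis. Let $\cA$ be the set of these axes and $\Lambda=\langle\cR\rangle$. We call $\cR$ \emph{complete} if
\begin{itemize}
\item $\cA$ contains the $d$ coordinate axes $(p_i,e_i)$,
\item $\cR$ contains $(t+1)^\alpha$ and $(\eta_2^\pm)^\alpha$ for each $\alpha\in\cA$,
\item $\Lambda$ contains the map $g_0$ from \eqref{eq:gu}.
\end{itemize}
Then $\Lambda$ contains $f^\alpha$ for all dyadic $f$ and all $\alpha\in\cA$, and in particular $\delta\in\Lambda$. By Lemma~\ref{lem:slide} we have $g_0\in\cG$. So every finite subset of $\cG$ lies in $\Lambda$ for some complete $\cR$.

Put $\Lambda_c=\Lambda\cap\cG_c$. We call $s\in\Lambda_c$ \emph{balanced} if
\begin{equation}\label{eq:bal}
\cj\gamma s=s\cdot\cj\tau s\qquad\text{for some }\gamma,\tau\in\Lambda .
\end{equation}

\begin{lemma}[Cutting Off]\label{lem:cut}
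Let $\cR$ be complete.
\begin{enumerate}
\item[(i)] On any given bounded set, each element of $\Lambda$ agrees with a balanced element of $\Lambda_c$.
\item[(ii)] Each commutator of two elements of $\Lambda_c$ is a commutator of two balanced elements.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements of $\Lambda$ which agree on each bounded set with some element of $\Lambda_c$ form a normal subgroup $\Lambda_*$. It contains $\delta$, since $\cj{\delta^{-n}}{g_0}=\delta$ on $2^nQ$. So it contains each translation $\tau\in\Lambda$, because $\tau=[\delta^{-1},\tau]$. Let $r=(\eta^\pm_\lambda)^{(\ell,v)}\in\cR$, and let $\tau$ be the translation by $\pm nv$. Then $[r,\tau]\in\Lambda_*$ agrees with $r$ on $\{\pm\ell\le n\}$. Letting $n\to\infty$ gives $r\in\Lambda_*$. Hence $\Lambda_*=\Lambda$.

Next, let $a\in\Lambda_c$ be supported in $nQ$, where $n\geq1$ is an integer. Let $\tau$ be the translation by $3ne_1$ and put $a_{(n)}=a\cdot\cj\tau{a^{-1}}$. Let $\gamma\in\Lambda$ act on the first coordinate by the dyadic map which is the identity on $(-\infty,n]$, has slope $4$ on $[n,2n]$, and equals $t+3n$ on $[2n,\infty)$. Then
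\[
\cj\gamma{a_{(n)}}=a\cdot\cj{\tau^2}{a^{-1}}=a_{(n)}\cdot\cj\tau{a_{(n)}} ,
\]
so $a_{(n)}$ is balanced. It agrees with $a$ on $nQ$, and $n$ is as large as we wish. This gives (i). If $b\in\Lambda_c$ is also supported in $nQ$, then $[a,b]=[a_{(n)},b_{(3n)}]$ by disjointness of supports. This gives (ii).
\end{proof}

\begin{lemma}[Slides Are Products of Commutators]\label{lem:perfect}
Every slide belongs to $\cG_c'$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cut}(i), conjugation by $\cG$ acts trivially on $\cG_c/\cG_c'$. Put $E=\cF/(\cF_c\cap\cG_c')$ and $E_c=\cF_c/(\cF_c\cap\cG_c')$. We must show that $E_c$ is trivial.

Since $\rho(\mu(\beta,\chi,2))=\chi$, the map $\rho$ is onto. Thus $E$ is a central extension of $\cC$ by $E_c$. Conjugation by $\sigma(t,w)=(2t,w)$ is an automorphism of $E$ which is the identity on $E_c$ and multiplication by $2$ on $\cC$. The commutator in $E$ defines a biadditive map $\varpi:\cC\times\cC\to E_c$. Applying $\sigma$ gives $\varpi(\beta,\beta')=\varpi(2\beta,2\beta')=4\varpi(\beta,\beta')$, so that $\varpi(3\beta,\beta')=0$ for all $\beta,\beta'$. Hence $\varpi=0$ and $E$ is abelian.

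For each $\beta\in\cC$, some element of $\cF$ equals $\sh_\beta$ on $\{t\ge0\}$: conjugate an element of $\rho^{-1}(\beta)$ by a translation in $t$. This element conjugates $\mu(0,\chi,\lambda)$ to $\mu(\beta,\chi,\lambda)$. So the class of $\mu(\beta,\chi,\lambda)$ in $E$ does not depend on $\beta$. Comparing slopes, we find
\[
\cj\sigma{\mu(0,\chi,\lambda)}=\mu(0,2\chi,\lambda)=\mu(0,\chi,\lambda)\circ\mu(\chi,\chi,\lambda).
\]
By Lemma~\ref{lem:slide}, $\sigma$ therefore acts on all of $E$ as multiplication by $2$. Since it fixes $E_c$ pointwise, $E_c=0$.
\end{proof}

\subsection{Two Estimates for Commuting Isometries}
The first estimate is a form of Shalom's splitting theorem for the reduced cohomology of a product \cite[Thm~3.1]{Sh1}. We include a proof. The positivity of the cross terms in it is also used in \cite{KKN}.

\begin{lemma}[Energies Add Up]\label{lem:add}
Consider a Hilbert action of a product $K=K_0\times\dots\times K_n$ of finitely generated groups. Let $S$ be a finite set. For $s\in S$, let $w_s=h_{0,s}h_{1,s}\cdots h_{n,s}$, where $h_{0,s}\in K_0$ and $h_{i,s}\in[K_i,K_i]$ for $i\ge1$. Then
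\[
\sum_{i=1}^n e\bigl((h_{i,s})_{s\in S}\bigr)\le e\bigl((w_s)_{s\in S}\bigr).
\]
\end{lemma}

\begin{proof}
Write $kx=\pi(k)x+b(k)$. Take finite symmetric generating sets $\Sigma_i$ of $K_i$, and let $\Sigma$ be their disjoint union. The cocycles for $\pi$ form a Hilbert space with squared norm $\sum_{k\in\Sigma}\|b(k)\|^2$. For each finite family $T$, the quantity $e(T)^{1/2}$ is a continuous seminorm of $b$ which vanishes on coboundaries. We may thus assume that $b$ is orthogonal to all coboundaries. This means that $\sum_i\xi_i=0$, where $\xi_i=\sum_{k\in\Sigma_i}b(k)$.

Let $k\in\Sigma_i$ and $l\in\Sigma_j$ with $i\ne j$. From $kl=lk$ we get $(1-\pi(l))b(k)=(1-\pi(k))b(l)$. Therefore
\begin{align*}
\|(1-\pi(l))b(k)\|^2&=\bigl\langle(1-\pi(k)^{-1})b(k),\,(1-\pi(l)^{-1})b(l)\bigr\rangle\\
&=\bigl\langle b(k)+b(k^{-1}),\,b(l)+b(l^{-1})\bigr\rangle .
\end{align*}
The sum of these terms over $k$ and $l$ is $4\langle\xi_i,\xi_j\rangle$, which is thus nonnegative. As $\|\sum_i\xi_i\|^2=0$, all the terms vanish. So $b(K_i)$ is fixed by $\pi(K_j)$ for $j\ne i$.

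Let $\cV$ be the space of vectors fixed by $\pi(K)$. Let $\cV_i$ be the space of vectors in $\cV^\perp$ which are fixed by $\pi(K_j)$ for all $j\ne i$. These spaces are $\pi(K)$-invariant. They are pairwise orthogonal, because the orthogonal projection onto the $\pi(K_i)$-fixed vectors commutes with $\pi(K)$, hence kills $\cV_i$, and it fixes $\cV_j$ for $j\neq i$. The $\cV$-component of $b$ is a homomorphism to an abelian group. So $b(h_{i,s})\in\cV_i$ for $i\ge1$, while $b(h_{0,s})\in\cV\oplus\cV_0$. Moreover, $b(w_s)=\sum_ib(h_{i,s})$.

Now let $x\in\cH$ have $\cV_i$-component $x_i$. For $i\ge1$, the $\cV_i$-component of $w_sx-x$ is $h_{i,s}x_i-x_i$. We conclude by summing squares over $i$ and $s$.
\end{proof}

The second estimate is Enflo's inequality for cubes in Hilbert space \cite{En}.

\begin{lemma}[Random Signs]\label{lem:enflo}
Let $r_1,\dots,r_n$ be commuting affine isometries of $\cH$ onto itself, and let $\epsilon_1,\dots,\epsilon_n$ be independent uniform signs. For all $x\in\cH$,
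\[
\EE\,\|r_1^{\epsilon_1}\cdots r_n^{\epsilon_n}x-x\|^2\le\sum_{i=1}^n\|r_ix-x\|^2 .
\]
\end{lemma}

\begin{proof}
Put $f(\epsilon)=\bigl(\prod_{\epsilon_i=1}r_i\bigr)x$, and expand $f(\epsilon)=\sum_If_I\prod_{i\in I}\epsilon_i$ over $I\subset\{1,\dots,n\}$. The left-hand side equals $\EE\|f(\epsilon)-f(-\epsilon)\|^2=4\sum_{\#I\text{ odd}}\|f_I\|^2$. Changing the sign $\epsilon_i$ moves $f(\epsilon)$ by exactly $\|r_ix-x\|$. So the right-hand side equals $4\sum_I\#I\,\|f_I\|^2$.
\end{proof}

\subsection{A Local Vanishing Result}\label{sec:local}

\begin{prop}[Local Vanishing]\label{prop:local}
Let $d\ge2$, and let $P\subset\cG_c'$ be finite. There exist a finitely generated group $H\subset\cG_c$ containing $P$ and a positive power $\phi$ of $\delta$ such that $\cj\phi H\subset[H,H]$ and $\cj\phi H$ is negligible in $H$.
\end{prop}

\begin{proof}
Take a complete $\cR$ with $P\subset[\Lambda_c,\Lambda_c]$. For $\alpha=(\ell_\alpha,v_\alpha)\in\cA$, put
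\[
\Omega_\alpha=\{tv_\alpha+w\mid |t|\le1,\ w\in\ker\ell_\alpha,\ |w|\le1\},\qquad \Omega=\bigcap_{\alpha\in\cA}\Omega_\alpha .
\]
These are compact convex symmetric neighbourhoods of $0$.

\smallskip\noindent\emph{Step I: Construction of $H$.}
The dyadic maps supported in $[-1,1]$ form a copy of Thompson's group $F$, which has two generators $f_1,f_2$ \cite{CFP}. For each $m\ge2$, it contains maps equal to $t\pm2^{-m}$ on $[-\frac12,\frac12]$. By Lemma~\ref{lem:cut}(i), we can choose a finite set $S_1$ of balanced elements such that, for each $\alpha\in\cA$, each of $f_1^\alpha$, $f_2^\alpha$ and the hinges in $\cR$ with axis $\alpha$ agrees on $\Omega_\alpha$ with an element of $S_1$. The maps $f_i^\alpha$ preserve $\Omega_\alpha$, and hinges commute with $\delta$. Hence, for each $r\in\cR$ with axis $\alpha$ and each $m\ge2$, there is $r^{(m)}$ with
\begin{equation}\label{eq:zoom}
r^{(m)}\in\langle S_1\rangle,\qquad r^{(m)}=\cj{\delta^m}r\ \text{ on }\tfrac12\Omega_\alpha .
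\end{equation}
Fix $L\ge1$ such that $\langle S_1\rangle$ is supported in $L\Omega$.

Let $\Theta\subset\R^d$ be the group of translations in $\Lambda$. It contains $\Z^d$. It is invariant under $\delta$ and under $(2t)^\alpha$, hence under $u\mapsto\ell_\alpha(u)v_\alpha$, for $\alpha\in\cA$. Since\footnote{This is where the argument breaks down for $d=1$.} $d\ge2$, one of the vectors $e_i-\ell_\alpha(e_i)v_\alpha$ is nonzero. Scaling it, we find a nonzero $u_\alpha\in\Theta\cap\ker\ell_\alpha\cap\frac18\Omega$. Put $D=\{0\}\cup\{u_\alpha\mid\alpha\in\cA\}$ and $N=\#D$. Then
\begin{equation}\label{eq:fewer}
\#\ell_\alpha(D)\le N-1\qquad\text{for all }\alpha\in\cA .
\end{equation}
For $\theta\in\{\frac12,\frac14,\frac18,\dots\}$ and $u\in D$, define elements of $\Lambda$ by
\[
a_u(p)=\theta p+u,\qquad a_{u,\alpha}=(\theta t+\ell_\alpha(u))^\alpha .
\]
They satisfy $a_u(\Omega)\subset\Omega$ and $a_{u,\alpha}(L\Omega_\alpha)\subset L\Omega_\alpha$. For a word $\bu=(u_1,\dots,u_n)\in D^n$, put
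\[
a_\bu=a_{u_1}\cdots a_{u_n},\qquad z_\bu=a_\bu(0)=\sum_{i=1}^n\theta^{i-1}u_i\in\tfrac14\Omega .
\]
We fix $\theta$ so small that, for all $n$, all $\alpha\in\cA$ and all $\bu,\bu'\in D^n$,
\begin{equation}\label{eq:sep}
\ell_\alpha(u_i)\ne\ell_\alpha(u_i')\text{ for some }i\quad\Longrightarrow\quad|\ell_\alpha(z_\bu)-\ell_\alpha(z_{\bu'})|>2L\theta^n .
\end{equation}
This is possible. Indeed, let $c>0$ be a lower bound for the gaps in the sets $\ell_\alpha(D)$. Considering the first such $i$, we see that the difference is at least $\theta^{n-1}(c-\theta/2)$ when $\theta<c$.

By Lemma~\ref{lem:cut}, there is a finite set $S_0\supset S_1$ of balanced elements such that
\begin{itemize}
\item $P\subset\langle S_0\rangle$,
\item each $a_u$ agrees on $\Omega$ with an element of $S_0$,
\item each $a_{u,\alpha}$ agrees on $L\Omega_\alpha$ with an element of $S_0$.
\end{itemize}
Let $X$ be a closed cube centred at $0$ which contains the supports of all elements of $S_0$. Let $\phi$ be a positive power of $a_0$ with $\phi(X)\subset\Omega$. We set
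\[
S=S_0\cup\cj\phi{S_0},\qquad H=\langle S\rangle\subset\Lambda_c .
\]
The group $H$ is supported in $X$.

\smallskip\noindent\emph{Step II: We have $\cj\phi H\subset[H,H]$.}
Let $\bu$ be a word, possibly empty, and let $j\ge1$. The map $a_\bu\phi^{j-1}$ is a product of maps $a_u$, so it agrees on $\Omega$ with some $h\in H$. As $\cj\phi H$ is supported in $\Omega$,
\begin{equation}\label{eq:copies}
\cj{a_\bu\phi^j}s=\cj h{(\cj\phi s)}\qquad\text{for all }s\in H .
\end{equation}
In particular $\cj{\phi^2}{S_0}\subset H$. Thus $\cj\phi H\subset H$, and all groups $\cj{a_\bu\phi^j}H$ lie in $H$.

Let $s\in S_0$, and write the elements $\gamma,\tau$ from \eqref{eq:bal} as words in $\cR$. Take $\delta^m=\phi^j$, with $j$ so large that $\delta^m$ sends $X$, and its images under all terminal segments of both words, into $\frac12\Omega$. Replace each letter $r$ by $r^{(m)}$. By \eqref{eq:zoom}, we obtain elements of $H$ which agree with $\cj{\phi^j}\gamma$ and $\cj{\phi^j}\tau$ on the support of $\cj{\phi^j}s$. By \eqref{eq:bal}, the class of $\cj{\phi^j}s$ in $H/[H,H]$ equals its own double, so it is trivial. By \eqref{eq:copies}, the same holds for $\cj\phi s$ and $\cj{\phi^2}s$. Hence
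\[
S':=\cj\phi S\subset[H,H].
\]

\smallskip\noindent\emph{Step III: Acting on many copies at once.}
Write each $s\in S'$ as a word in $\cR$. Let $Y$ be a bounded set containing $X$ and its images under all terminal segments of these words. Fix $m\ge2$ such that $\delta^m$ is a power of $\phi$ and $\delta^m(Y)\subset\frac14\Omega$. Only the integer $n\ge1$ will vary from now on, and constants $C$ do not depend on it.

Put $\psi_\bu=a_\bu\delta^m$ for $\bu\in D^n$, and $Z_\alpha=\{\ell_\alpha(z_\bu)\mid\bu\in D^n\}$. By \eqref{eq:fewer} and \eqref{eq:sep}, we have $\#Z_\alpha\le(N-1)^n$, and for each $\alpha$ the slabs
\[
\Pi_{\alpha,y}=\{p\mid |\ell_\alpha(p)-y|\le L\theta^n\},\qquad y\in Z_\alpha,
\]
are pairwise disjoint. Let $r\in\cR$ have axis $\alpha$, and let $y=\ell_\alpha(z_\bu)$. Define
\[
b_{\alpha,y}=(\theta^nt+y)^\alpha=a_{u_1,\alpha}\cdots a_{u_n,\alpha},\qquad r_y=\cj{b_{\alpha,y}}{r^{(m)}} .
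\]
On $L\Omega_\alpha$, which contains $\supp r^{(m)}$, the map $b_{\alpha,y}$ agrees with a product of $n$ elements of $S_0$. Therefore
\begin{equation}\label{eq:rows}
r_y\in H\text{ has length at most $Cn$ with respect to $S$,}\qquad \supp r_y\subset\Pi_{\alpha,y}.
\end{equation}
Since $z_\bu\in\frac14\Omega$, we have
\begin{equation}\label{eq:incl}
\psi_\bu(Y)\subset a_\bu(\tfrac14\Omega)\subset b_{\alpha,y}(\tfrac12\Omega_\alpha)\subset\Pi_{\alpha,y}.
\end{equation}
The maps $\psi_\bu$ and $b_{\alpha,y}\delta^m$ are product maps for the splitting $\R v_\alpha\oplus\ker\ell_\alpha$, with the same first factor. So they conjugate $r$ to the same ridge map. By \eqref{eq:zoom} and \eqref{eq:incl},
\begin{equation}\label{eq:site}
r_y=\cj{\psi_\bu}r\quad\text{on }\psi_\bu(Y).
\end{equation}
Since $\cA$ contains the coordinate axes, \eqref{eq:sep} and \eqref{eq:incl} also show that the sets $\psi_\bu(Y)$, $\bu\in D^n$, are pairwise disjoint.

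Take independent uniform signs $\epsilon(\alpha,y)$, for $\alpha\in\cA$ and $y\in Z_\alpha$. For $r\in\cR$ with axis $\alpha$, put
\[
\tilde r=\prod_{y\in Z_\alpha}r_y^{\epsilon(\alpha,y)}\in H .
\]
The factors commute by \eqref{eq:rows}. For $s\in S'$, let $w_s\in H$ be obtained from the word for $s$ by replacing each letter $r$ by $\tilde r$. Call $\bu\in D^n$ \emph{good} if $\epsilon(\alpha,\ell_\alpha(z_\bu))=1$ for all $\alpha\in\cA$. Each $\bu$ is good with probability $2^{-\#\cA}$. If $\bu$ is good, then \eqref{eq:rows}--\eqref{eq:site} give $\tilde r=\cj{\psi_\bu}r$ on $\psi_\bu(Y)$ for all $r\in\cR$. By the choice of $Y$,
\begin{equation}\label{eq:good}
w_s=\cj{\psi_\bu}s\quad\text{on }\psi_\bu(X),\qquad\text{for all $s\in S'$ and all good $\bu$.}
\end{equation}

\smallskip\noindent\emph{Step IV: Comparing energies.}
Fix a Hilbert action of $H$ and $x\in\cH$. For given signs, the groups $K_\bu=\cj{\psi_\bu}H\subset H$ with $\bu$ good are supported in the disjoint sets $\psi_\bu(X)$. By \eqref{eq:good}, the elements
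\[
h_{0,s}=w_s\prod_{\bu\text{ good}}\cj{\psi_\bu}{s^{-1}}\in H,\qquad s\in S',
\]
are the identity on all these sets. So they generate a group $K_0$ which commutes with the groups $K_\bu$. By Step II we have $\cj{\psi_\bu}{S'}\subset[K_\bu,K_\bu]$, and by \eqref{eq:copies} we have $e(\cj{\psi_\bu}{S'})=e(S')$. Lemma~\ref{lem:add} and the triangle inequality give
\[
\#\{\text{good }\bu\}\cdot e(S')\le\sum_{s\in S'}\|w_sx-x\|^2\le C\sum_{r\in\cR}\|\tilde rx-x\|^2 .
\]
We take expectations, and apply Lemma~\ref{lem:enflo} and \eqref{eq:rows}. This yields
\begin{equation}\label{eq:count}
2^{-\#\cA}\,N^n\,e(S')\le C\sum_{r\in\cR}\sum_{y}\|r_yx-x\|^2\le C\,n^2(N-1)^n .
\end{equation}
Letting $n\to\infty$, we obtain $e(S')=0$. So $\cj\phi H=\langle S'\rangle$ is negligible in $H$.
\end{proof}

\subsection{Tame Atlases}\label{sec:tame}
A PL atlas of $M$ is \emph{tame} if each transition map agrees, near each point of its domain, with an element of $\widehat\cG$.

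\begin{lemma}[Existence of a Tame Atlas]\label{lem:tame}
A closed smoothable PL manifold has a tame atlas.
\end{lemma}

\begin{proof}
We use Whitehead's secant approximation \cite[Thm~9.6]{Mu}: a map from a finite complex to $\R^d$ which is smooth on each simplex can be approximated by a PL map, uniformly together with its derivative on the simplices of a subdivision.

Fix a Riemannian metric and a small $\varepsilon>0$. Each point has a smooth chart $\kappa$ whose derivative is everywhere $(1+\varepsilon)$-bi-Lipschitz. Near this point, take a PL map $\hat\kappa$ whose derivative on each simplex is $\varepsilon$-close to that of $\kappa$. Then $\hat\kappa\kappa^{-1}-\id$ is a contraction on a small ball, so $\hat\kappa$ restricts to a PL chart.

Consider two such charts $\hat\kappa_1,\hat\kappa_2$ at a point $x$. Near $\hat\kappa_2(x)$, all linear parts of $\hat\kappa_1\hat\kappa_2^{-1}$ are $O(\varepsilon)$-close to the almost orthogonal matrix $D_x\kappa_1(D_x\kappa_2)^{-1}$. Let $\varepsilon$ be small in terms of $d$. Up to composition with affine maps, the transition map is then $\id+\xi$ on some cube $cQ$, where $\xi$ is PL, $\xi(0)=0$, and $\xi$ is $\frac12$-Lipschitz for $|\cdot|$. Replace each component $\xi_i$ by $[\xi_i]_\omega$, with $\omega(p)=\frac12(c-|p|)$, and extend it by zero outside $cQ$. This changes neither the germ at $0$ nor the Lipschitz bound. The maps $f_j=\id+\sum_{i\le j}\xi_ie_i$ are now PL homeomorphisms of $\R^d$, and each $f_jf_{j-1}^{-1}$ is a slide. By Lemma~\ref{lem:slide}, $\id+\xi=f_d\in\cG$.
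\end{proof}

We fix a maximal tame atlas, and \emph{chart} now refers to this atlas. A \emph{slide of $M$} is a slide whose support lies in the image of a chart, transported to $M$ and extended by the identity. For $W\subset M$ open, let $G(W)$ be the group generated by the slides of $M$ supported in $W$. A \emph{cube} of $M$ is a set $\kappa^{-1}(Q)$, where $\kappa$ is a chart whose image contains $3Q$. Each point is the centre of arbitrarily small cubes.

\begin{lemma}[Fragmentation]\label{lem:frag}
Let $W\subset M$ be open.
\begin{enumerate}
\item[(i)] If $W$ is a union of open sets $U_i$, then the groups $G(U_i)$ generate $G(W)$.
\item[(ii)] Let $c\in G(M)$ send $W$ into the domain of a chart. Then $\cj c{G(W)}$, read in this chart, is contained in $\cG_c'$.
\item[(iii)] For each cube $V$, the group $G(W)$ is generated by its elements $k$ with $k(V)\subset V$.
\item[(iv)] We have $G(M)\subset\PL_0(M)$, with equality if $d=2$.
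\end{enumerate}
\end{lemma}

\begin{proof}
(i) We show that a slide $\id+\chi v$ of $\R^d$ is a product of slides with arbitrarily small supports contained in $\supp\chi$. Using the hat functions of a fine triangulation on which $\chi$ is simplexwise affine, write $\chi=\sum_{i=1}^I\chi_i$, where each $\chi_i$ has small support contained in $\supp\chi$. For large $n$, all the maps
\[
\id+\Bigl(\frac kn\chi+\frac1n\sum_{i\le j}\chi_i\Bigr)v,\qquad 0\le k<n,\quad 0\le j\le I,
\]
have positive derivative along $v$, so they are slides. In lexicographic order, they lead from $\id$ to $\id+\chi v$. If $f$ and $f'$ are consecutive, then $f^{-1}f'$ is a slide supported in some $\supp\chi_i$.

(ii) By Lemma~\ref{lem:slide}, composing the given chart with $c$ gives a chart $\kappa$ defined on $W$. Consider a slide supported in $W$ and defined in a chart $\kappa'$. By the proof of (i), it is a product of slides in $\kappa'$ such that $\kappa(\kappa')^{-1}$ agrees with an element of $\widehat\cG$ on each of their supports. We conclude by Lemma~\ref{lem:perfect}, since $\widehat\cG$ normalises $\cG_c'$.

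(iii) Let $G_V$ be the group generated by the elements $k\in G(W)$ with $k(V)\subset V$. By (i), it suffices to find, for each $x\in W$, an open neighbourhood $U\subset W$ with $G(U)\subset G_V$. If $x\notin\partial V$, take $U$ inside $V$ or disjoint from $V$.

Let $x\in\partial V$, and work in the chart in which $V=Q$. Take a slide $k(p)=p-\chi(p)x$ supported in $W\cap(x+Q)$, with $0\le\chi\le1$ and $\chi(x)>0$. For $p\in Q\cap\supp\chi$, the point $k(p)$ is a convex combination of $p$ and $p-x\in Q$. So $k(V)\subset V$. Also, $k^{-1}(x)=\lambda x$ with $\lambda>1$, so that $x\notin k(V)$. Put $U=W\setminus k(V)$. For $s\in G(U)$ we have $sk(V)=k(V)\subset V$. Hence $s=(sk)k^{-1}\in G_V$.

(iv) The inclusion follows from (i) and the Alexander trick. For the converse we use two classical results. First, for any open cover of $M$, each element of $\PL_0(M)$ is a product of PL homeomorphisms supported in members of the cover \cite[Thm~6.2]{Hu}. Second, a PL homeomorphism of a convex polygon which fixes the boundary pointwise is obtained by moving the vertices of some triangulation one at a time, finitely often, without collapsing any triangle (Ho \cite{Ho}, see also \cite{BCH}). Each such move is a slide. It remains to cover $M$ by charts with convex images.
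\end{proof}

\begin{remark}[Perfectness]
For $d=2$, Lemma~\ref{lem:perfect} and Ho's theorem show that the group of compactly supported PL homeomorphisms of the plane is perfect. This was first proved by Nariman \cite{Nar}, using classifying spaces of PL foliations.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proofmain}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $B_0\subset G(M)$ be finite. By Lemma~\ref{lem:frag}(iv), it suffices to find a group $\Gamma\supset B_0$ with the stated properties. We fix a chart whose image contains $3Q$, and identify its domain with its image. In particular, the maps $g_u$ from \eqref{eq:gu} lie in $G(M)$.

\smallskip\noindent\emph{Step I: A cover.}
The orbits of $G(M)$ are open, so $G(M)$ is transitive on $M$. By \eqref{eq:gu}, each cube is contracted to its centre by the powers of an element of $G(M)$. So each point has a neighbourhood which some element of $G(M)$ sends into $Q$. Using a Lebesgue number of this cover, we find small cubes $V_1,\dots,V_J$, whose interiors $W_j$ cover $M$, and elements $c_j\in G(M)$ with
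\[
c_j(U_j)\subset Q,\qquad\text{where }U_j=\bigcup\{W_i\mid V_i\cap V_j\ne\emptyset\}.
\]
Taking $V_J$ centred at $0\in Q$, we may assume that $c_J=\id$. By Lemma~\ref{lem:frag}(i), there are finite sets $B_j\subset G(W_j)$, $1\le j\le J$, such that $\langle B_1,\dots,B_J\rangle$ contains $B_0$, all $c_j$ and all $g_u$.

We define finite sets $T_{i,j}\subset G(W_i)$, for $1\le i\le j\le J$, by downward induction on $j$. Put $T_{i,J}=B_i$. Let $i<j$. If $V_i\cap V_j=\emptyset$, put $T_{i,j-1}=T_{i,j}$. Otherwise, use Lemma~\ref{lem:frag}(iii) to choose $T_{i,j-1}$ such that
\begin{equation}\label{eq:T}
T_{i,j}\subset\langle T_{i,j-1}\rangle,\qquad k(V_j)\subset V_j\quad\text{for all }k\in T_{i,j-1}.
\end{equation}
Thus \eqref{eq:T} holds in both cases. Let $L_j\subset G(U_j)$ be generated by $T_{j,j}$ and by the sets $T_{i,j-1}$ with $i<j$ and $V_i\cap V_j\ne\emptyset$.

\smallskip\noindent\emph{Step II: The group $\Gamma$.}
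The groups $\cj{c_j}{L_j}$ are finitely generated and supported in $Q$. By Lemma~\ref{lem:frag}(ii), they lie in $\cG_c'$. Proposition~\ref{prop:local} gives a group $H$ containing all of them, and a map $\phi=\delta^q$. Choose $n$ such that $H_*=\cj{\phi^n}H$ is supported in $W_J\subset Q$. By the Alexander trick, $H_*\subset\PL_0(M)$. We set
\[
\Gamma=\langle B_1,\dots,B_J,H_*\rangle\subset\PL_0(M).
\]
This group is finitely generated and contains $B_0$. The element $g=g_0^q\in\Gamma$ agrees with $\phi$ on $Q$. Hence $\cj g{H_*}$ is negligible in $H_*$, and
\begin{equation}\label{eq:into}
\cj g{H_*}\subset[H_*,H_*],\qquad \cj{g^nc_j}{L_j}\subset H_* .
\end{equation}
In particular, $L_j\subset\Gamma$. We now replace $L_J$ by $\langle L_J,H_*\rangle$. Since $c_J=\id$, \eqref{eq:into} still holds.

\smallskip\noindent\emph{Step III: Property (T).}
Let $K_j$ be the group of elements of $L_j$ which are supported in $V_j$. Hypotheses (a) and (b) of Theorem~\ref{thm:crit} hold for $H_*$, by Step II. To check (c), we show by induction on $j$ that $T_{i,j}\subset\Gamma_j$ for all $i\le j$.

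First, $T_{j,j}\subset K_j\subset\Gamma_j$. Next, let $i<j$ and $k\in T_{i,j-1}$. By induction, $k\in\Gamma_{j-1}$. If $V_i\cap V_j=\emptyset$, then $k$ commutes with $K_j$. Otherwise, $k\in L_j$ and $k(V_j)\subset V_j$. In both cases $\cj k{K_j}\subset K_j$, so $k\in\Gamma_j$. By \eqref{eq:T}, $T_{i,j}\subset\Gamma_j$.

Thus $\Gamma_J$ contains $B_1,\dots,B_J$. It also contains $K_J\supset H_*$, so $\Gamma_J=\Gamma$. By Theorem~\ref{thm:crit}, $\Gamma$ has property (T).

\smallskip\noindent\emph{Step IV: Minimality and simplicity.}
Let $U\subset M$ be open and nonempty. It meets some $W_i$, and $c_i(U\cap W_i)$ contains a dyadic subcube of $Q$. By \eqref{eq:gu}, this subcube is the image of $Q$ under a product of maps $g_u$. Hence $\Gamma$ can send $Q$, and therefore each $U_j$, into $U$. So the action is minimal and $\Gamma$ is infinite.

We have $B_j\subset L_j$ by \eqref{eq:T}. So \eqref{eq:into} shows that $\Gamma$ is perfect. We finish with the classical commutator argument, see \cite{Ep}. Let $\Gamma_*$ be a nontrivial normal subgroup. Let $a,b\in B_1\cup\dots\cup B_J\cup H_*$. If $a$ and $b$ do not commute, they are supported in a common $U_j$. Some element of $\Gamma_*$ moves a nonempty open set off itself. By the previous paragraph, a conjugate $\nu\in\Gamma_*$ of this element moves $U_j$ off itself. Then $[a,b]=[[a,\nu],b]\in\Gamma_*$. So $\Gamma/\Gamma_*$ is abelian, and hence trivial.
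\end{proof}

\section{Proof of Theorem~\ref{thm:crit} on the Criterion for Property (T)}\label{sec:crit}

Fix finite generating sets $\Sigma$ of $\Gamma$ and $S$ of $H$. Let $\mathbb B_R$ be the ball of radius $R$ in $\Gamma$ with respect to $\Sigma$. We argue by contradiction, assuming that $\Gamma$ does not have property (T). By a theorem of Shalom \cite[Thm~6.1]{Sh1} (see also Mok \cite{Mok} and Korevaar--Schoen \cite{KS}), a finitely generated group without property (T) has a Hilbert action without almost fixed points. After scaling, we thus have a Hilbert action of $\Gamma$ on $\cH$ with
\begin{equation}\label{eq:unif}
\Delta_\Sigma(x)\ge1\qquad\text{for all }x\in\cH .
\end{equation}

We fix a nonprincipal ultrafilter $\cU$ on the positive integers. Given points $x_n\in\cH$ and numbers $\lambda_n>0$, the \emph{ultralimit with base points $x_n$ and units $\lambda_n$} consists of the sequences $(z_n)$ with $\sup_n\|z_n-x_n\|/\lambda_n<\infty$. It carries the distance $\lim_\cU\|z_n-z'_n\|/\lambda_n$, and sequences at distance zero are identified. This is again a Hilbert space. A subgroup generated by a finite set $T$ acts on it by affine isometries as soon as $\sup_n\Delta_T(x_n)/\lambda_n<\infty$.

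\subsection{Almost Fixed Points at Logarithmic Distance}\label{sec:halve}

\begin{lemma}[Halving the Displacement]\label{lem:halve}
There is $R$ such that, for each $x\in\cH$, some $x'\in\conv(\mathbb B_Rx)$ satisfies $\Delta_S(x')\le\frac12\Delta_S(x)$.
\end{lemma}

\begin{proof}
Otherwise, for each $n$ there is $x_n$ with $\Delta_S>\frac12\Delta_S(x_n)$ on $\conv(\mathbb B_nx_n)$. In particular, $\Delta_S(x_n)>0$. The group $H$ acts on the ultralimit with base points $x_n$ and units $\Delta_S(x_n)$. Let $x$ be the point $(x_n)$ of this ultralimit.

A finite convex combination $z=\sum_hc_h\,hx$, with $h\in H$, is represented by $z_n=\sum_hc_h\,hx_n$. For large $n$ we have $g^{-1}z_n\in\conv(\mathbb B_nx_n)$, so that
\[
\Delta_{\cj gS}(z_n)=\Delta_S(g^{-1}z_n)>\tfrac12\Delta_S(x_n).
\]
Hence $\Delta_{\cj gS}\ge\frac12$ on the closed convex hull of $Hx$. The nearest point projection onto this hull is $1$-Lipschitz and commutes with $H$, which contains $\cj gS$. So $\Delta_{\cj gS}\ge\frac12$ on the whole ultralimit. This contradicts hypothesis (a).
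\end{proof}

For integers $t\ge0$, put
\[
\lambda(t)=\inf\{\Delta_\Sigma(y)\mid y\in\cH,\ \Delta_S(y)\le2^{-t}\}.
\]

\begin{lemma}[Linear Growth]\label{lem:lin}
There is $C$ such that $1\le\lambda(t)\le C(1+t)$ for all $t\ge0$.
\end{lemma}

\begin{proof}
The lower bound is \eqref{eq:unif}. Start from any $x_0$ and apply Lemma~\ref{lem:halve} $n$ times. We get a point $x_n$ with $\Delta_S(x_n)\le2^{-n}\Delta_S(x_0)$. Since the action is affine, $x_n\in\conv(\mathbb B_{nR}x_0)$. Hence $\|x_n-x_0\|\le nR\,\Delta_\Sigma(x_0)$. The upper bound follows, because $\Delta_\Sigma$ is Lipschitz.
\end{proof}

\subsection{A Limit Action with Fixed Points}\label{sec:limit}
The next proposition produces true fixed points for $H$, and keeps the lower bound \eqref{eq:unif} on a set of such points.

\begin{prop}\label{prop:limit}
There is a Hilbert action of $\Gamma$ on a space $\cH_\infty$, and there are closed convex subsets $\Phi(K)\subset\cH_\infty$, possibly empty and indexed by the subgroups $K$ of $\Gamma$, such that:
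\begin{enumerate}
\item[(i)] $K$ fixes $\Phi(K)$ pointwise.
\item[(ii)] $\Phi(K')\supset\Phi(K)$ if $K'\subset K$, and $\Phi(\cj\gamma K)=\gamma\Phi(K)$ for all $\gamma\in\Gamma$.
\item[(iii)] $\Phi(H)\ne\emptyset$, and $\Delta_\Sigma\ge1$ on $\Phi(H)$.
\end{enumerate}
\end{prop}

\begin{proof}
For each $n\ge1$ there is $t_n\ge0$ with $\lambda(t_n+n)\le2\lambda(t_n)$. Otherwise $\lambda(kn)\ge2^k$ for all $k$, contrary to Lemma~\ref{lem:lin}. So we can choose $y_n\in\cH$ with
\[
\Delta_S(y_n)\le2^{-t_n-n},\qquad\Delta_\Sigma(y_n)\le3\lambda(t_n).
\]
Let $\cH_\infty$ be the ultralimit with base points $y_n$ and units $\lambda(t_n)$. The group $\Gamma$ acts on it. Let $\Phi(K)$ be the closure of the set of points which have a representative $(z_n)$ with
\begin{equation}\label{eq:strong}
\lim_\cU\,2^{t_n}\|kz_n-z_n\|=0\qquad\text{for each }k\in K .
\end{equation}
This set is convex and satisfies (ii). It satisfies (i) since $\lambda(t_n)\ge1$. The point $(y_n)$ lies in $\Phi(H)$. Finally, if \eqref{eq:strong} holds for $K=H$, then $\Delta_S(z_n)\le2^{-t_n}$ for $\cU$-almost all $n$. For these $n$ we have $\Delta_\Sigma(z_n)\ge\lambda(t_n)$. This gives (iii), by continuity of $\Delta_\Sigma$.
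\end{proof}

\subsection{Proof of Theorem~\ref{thm:crit}}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
By hypothesis (b) and Proposition~\ref{prop:limit}, each $\Phi(K_j)$ is nonempty. Take any $x_0\in\cH_\infty$, and let $x_j$ be the point of $\Phi(K_j)$ nearest to $x_{j-1}$. We show by induction that $\Gamma_j$ fixes $x_j$. This is clear for $j=0$.

Let $j\ge1$. The group $K_j$ fixes $x_j$, by Proposition~\ref{prop:limit}(i). Let $k\in\Gamma_{j-1}$ satisfy $\cj k{K_j}\subset K_j$. Then
\[
x_j\in\Phi(K_j)\subset\Phi(\cj k{K_j})=k\,\Phi(K_j).
\]
Since $k$ fixes $x_{j-1}$, the unique point of $k\Phi(K_j)$ nearest to $x_{j-1}$ is $kx_j$, and $\|kx_j-x_{j-1}\|=\|x_j-x_{j-1}\|$. The point $x_j$ lies in the same set, at the same distance from $x_{j-1}$. Hence $kx_j=x_j$. By \eqref{eq:chain}, $\Gamma_j$ fixes $x_j$.

By hypothesis (c), $x_J$ is fixed by $\Gamma$. But $x_J\in\Phi(K_J)\subset\Phi(H)$, so $\Delta_\Sigma(x_J)\ge1$ by Proposition~\ref{prop:limit}(iii). This contradiction shows that $\Gamma$ has property (T).
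\end{proof}

\end{document}
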